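\documentclass[10pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\hvol}{\widehat{\operatorname{vol}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{The spectrum of the minimal model program with scaling}
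\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Fujita's spectrum conjecture from the pseudo-effective threshold to all the critical values of the minimal model program with scaling. For polarized manifolds of a fixed dimension these values form a set which is finite away from $0$. We bound their numerators explicitly, and we show that the exponent in the bound is optimal up to a constant factor.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth complex projective variety and let $H$ be an ample Cartier divisor on it. We call $(X,H)$ a polarized manifold. Adjunction theory follows the divisor $K_X+tH$ as $t$ decreases. The divisor is ample for large $t$. It stops being ample at the nef threshold, and it leaves the pseudo-effective cone at
\[
\tau(X,H)=\inf\{t\geq 0 \mid K_X+tH \text{ is pseudo-effective}\}.
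\]
By the Cone Theorem, the nef threshold is a rational number with numerator at most $\dim X+1$. Fujita \cite{Fuj92,Fuj96} conjectured that $\tau(X,H)$ is also discrete away from $0$, and this was proved by Di Cerbo.

\begin{theorem}[{\cite[Theorem 1.2]{DiC17}}]\label{dicerbo}
For every $n\geq 1$ and $\epsilon>0$, only finitely many numbers $\tau(X,H)\geq\epsilon$ arise from polarized manifolds of dimension $n$.
\end{theorem}

These two thresholds are the ends of a longer sequence. Run the $K_X$-MMP with scaling of $H$,
\[
X=X_0\dashrightarrow X_1\dashrightarrow X_2\dashrightarrow\cdots,
\qquad
\lambda_i=\inf\{t\geq 0 \mid K_{X_i}+tH_{X_i}\text{ is nef}\}.
\]
We call the positive numbers among $\lambda_0\geq\lambda_1\geq\cdots$ the \emph{critical values} of $(X,H)$. They are the values of $t$ at which the ample model of $K_X+tH$ changes. The first one is the nef threshold, and the last one is $\tau(X,H)$ if $X$ is uniruled. The Cone Theorem and Theorem \ref{dicerbo} say nothing uniform about the others. These are computed on singular varieties, and they usually correspond to birational contractions, to which the boundedness of Fano varieties does not apply. Our main result is that the spectrum conjecture holds for all of them.

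\begin{theorem}\label{main}
Fix $n\geq 1$, and let $C_n$ be the set of all critical values of all polarized manifolds of dimension $n$. Then $C_n\cap[\epsilon,\infty)$ is finite for every $\epsilon>0$.

More precisely, let $t$ be a critical value of a polarized manifold $(X,H)$ of dimension $n$. Then $t$ is rational, and its numerator is at most
\[
3(n+2)^{3n+3}\,t^{-n}.
\]
If $t\neq\tau(X,H)$, then its numerator is at most $3(n+1)^{3n}\,t^{-(n-1)}$.
\end{theorem}

Thus the number of ample models of $K_X+tH$ with $t\geq\epsilon$ is bounded in terms of $n$ and $\epsilon$ alone. No bound on $H^n$ or on the Picard number is assumed. The finiteness also holds for several polarizations at once.

\begin{theorem}\label{geography}
Fix $n,k\geq 1$ and $\epsilon>0$. There is a finite set $\mathcal{A}$ of rational hyperplanes in $\rr^k$ with the following property. Let $X$ be a smooth projective variety of dimension $n$, let $H_1,\dots,H_k$ be ample Cartier divisors, and let $\Omega$ be a connected component of $(\epsilon,\infty)^k\setminus\bigcup\mathcal{A}$. Then the divisors $K_X+\sum t_iH_i$ with $(t_1,\dots,t_k)\in\Omega$ either all fail to be pseudo-effective, or all have the same ample model.
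\end{theorem}

The strongest statement one could hope for is that the numerators in $C_n$ are bounded in terms of $n$, as in the Cone Theorem. For $\tau(X,H)$ this follows from Birkar's theorem on the boundedness of Fano varieties \cite{Bir21}. We show that it is false for the intermediate critical values.

\begin{theorem}\label{growth}
Fix $n\geq 3$ and let $k=\lfloor n/3\rfloor$. There are arbitrarily small $t\in C_n$ whose numerator is at least $(8t)^{-k/2}$. They are critical values of polarized toric manifolds.
\end{theorem}

So the numerators grow like a power of $1/t$ whose exponent is linear in $n$. We do not determine the best exponent. By the two theorems and \cite{Bir21}, it lies between $\frac12\lfloor n/3\rfloor$ and $n-1$.

Theorem \ref{dicerbo} has been extended in other directions. Han and Li \cite{HL20} allow $\epsilon$-lc singularities and nef and big divisors, and they treat the pseudo-effective polytope of several divisors. Di Cerbo \cite{DiC16} proved the ascending chain condition for $\tau$ in the presence of a reduced boundary. All these results concern the boundary of the pseudo-effective cone. For the whole set of critical values the hypotheses are more rigid. Finiteness fails if $X$ is only terminal or if $H$ is only nef and big, and the ascending chain condition fails with a reduced boundary. See Examples \ref{nef} and \ref{log}.

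The proofs of Theorems \ref{main} and \ref{geography} use local volumes instead of the boundedness of Fano varieties. The closest earlier work is that of Han, Qi and Zhuang \cite{HQZ25}. They bound local volumes, and hence Cartier indices, along any MMP with big boundary, with constants that depend on the initial pair. Two ideas come from their paper: bounding local volumes by a linear series carried along the MMP, and applying this to a relative cone over an extremal contraction. To obtain constants that do not depend on $(X,H)$, we count only the sections that vanish to low order along a given valuation. We then recover the numerator of a critical value from the Cartier index of a divisor on a relative cone. The passage from volumes to indices is a theorem of Xu and Zhuang \cite{XZ21}.

\section{Preliminaries}

We work over $\cc$ and follow \cite{KM98}. A divisorial valuation is a positive multiple of $\ord_F$ for a prime divisor $F$ over the variety. We write $A_Y(v)$ for its log discrepancy, and $v(D)$ for its value on a $\qq$-Cartier divisor $D$. Canonical divisors on birational varieties are defined by the same rational top form $\omega$. Then $A_Y(v)+v(K_Y)$ depends only on $\omega$ and $v$, and we call it the log order of $\omega$ at $v$.

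\begin{definition}
Let $X\dashrightarrow Y$ be a birational contraction of normal projective varieties. Let $D$ be an $\rr$-Cartier divisor on $X$ whose pushforward $D_Y$ is $\rr$-Cartier. The map is \emph{$D$-non-positive} if $v(D)\geq v(D_Y)$ for every divisorial valuation $v$.
\end{definition}

If $D$ is nef, then the negativity lemma gives the opposite inequality $v(D)\leq v(D_Y)$.

The MMP with scaling of an ample divisor exists by \cite{BCHM10}. For each $t>0$, after finitely many steps it reaches either a Mori fiber space or a model on which $K+tH$ is nef. We will use the following standard properties.

\begin{theorem}[{\cite{BCHM10,KM98}}]\label{mmp}
Let $t=\lambda_i$ be a critical value of a polarized manifold $(X,H)$ of dimension $n$, and put $Y=X_i$. Then $t$ is rational, $t\leq n+1$, the variety $Y$ is $\qq$-factorial, and $X\dashrightarrow Y$ is $(K_X+tH)$-non-positive. There is an extremal contraction $g\colon Y\to Z$ such that $H_Y$ is $g$-ample and $K_Y+tH_Y\sim_{\qq,Z}0$. If $\dim Z<n$, then $t=\tau(X,H)$.
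\end{theorem}

Next, let $y$ be a closed point of a klt variety $Y$ of dimension $n$. For a valuation $v$ centered at $y$ put
\[
\fa_\lambda(v)=\{f\in\oo_{Y,y}\mid v(f)\geq\lambda\},
\qquad
\vol(v)=\lim_{\lambda\to\infty}\frac{\dim\oo_{Y,y}/\fa_\lambda(v)}{\lambda^n/n!}.
\]
The limit exists and equals $\lim_j\mult(\fa_j(v))/j^n$ by \cite{Cut13}. Following Li \cite{Li18}, the local volume is
\[
\hvol(y,Y)=\inf_v A_Y(v)^n\vol(v).
\]

\begin{theorem}\label{xz}
Let $y\in Y$ be as above.
\begin{enumerate}
\item The Cartier index at $y$ of a $\qq$-Cartier Weil divisor is at most $n^n/\hvol(y,Y)$.
\item The infimum defining $\hvol(y,Y)$ can be taken over divisorial valuations. If $\Gm$ acts on $Y$ and fixes $y$, it can be taken over invariant divisorial valuations.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) is a consequence of \cite[Corollary 1.4]{XZ21}, recorded in \cite[Section 2.3]{HQZ25}.

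For (2), a minimizer $v$ exists by \cite{Blu18} and is invariant by \cite[Corollary 1.2]{XZ21}. The threshold $\lct(\fa_j(v))$ is computed by a divisor on an equivariant log resolution, and this divisor is invariant. Let $v_j$ be its valuation, normalized by $v_j(\fa_j(v))=j$. Then $A_Y(v_j)=j\lct(\fa_j(v))\leq A_Y(v)$ and $\vol(v_j)\leq\mult(\fa_j(v))/j^n$. Now let $j\to\infty$.
\end{proof}

Finally, we need three facts about a smooth point.

\begin{theorem}\label{smooth}
Let $x$ be a closed point of a smooth projective variety $X$ of dimension $n$.
\begin{enumerate}
\item If $L$ is ample and base point free and $0<\delta<1$, then the map $H^0(X,jL)\to\oo_{X,x}/\fm_x^{\lceil\delta j\rceil}$ is surjective for $j\gg0$ \cite[Theorem 5.1.17 and Example 5.1.18]{Laz04}.
\item For nonzero ideals $\fa,\fb\subset\fm_x$ we have $\lct_x(\fa+\fb)\leq\lct_x(\fa)+\lct_x(\fb)$ \cite[Theorem 2.9]{DK01}.
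\item For an $\fm_x$-primary ideal $\fb$ we have $\dim\oo_{X,x}/\fb\geq n^n/(n!\,\lct_x(\fb)^n)$ \cite[Theorem 1.1]{dFEM04}.
\end{enumerate}
\end{theorem}

\section{Finiteness of critical values}

Fix a polarized manifold $(X,H)$ of dimension $n$ and a number $0<t\leq n+1$. It is convenient to replace $H$ by a free divisor. Put
\[
m=(n+1)^2,\qquad L=K_X+mH,\qquad u=\frac{t}{m-t}.
\]
The divisor $L$ is ample by the Cone Theorem, and it is base point free by Angehrn--Siu \cite{AS95} because $m>\binom{n+1}{2}$. We have
\begin{equation}\label{rescale}
K_X+tH=\Big(1-\frac tm\Big)(K_X+uL),\qquad \frac{t}{(n+1)^2}\leq u\leq1 .
\end{equation}
We regard sections of Weil divisors as rational functions, and $e$ denotes Euler's number.

\begin{lemma}\label{sections}
Let $v$ be a divisorial valuation on $X$ and let $\alpha=A_X(v)$. For all $j\gg0$ there is a subspace $V_j\subset H^0(X,jL)$ with $\dim V_j\geq j^n/(e\,n!)$ such that
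\[
0\leq v(\dv f+jL)<j\alpha\qquad\text{for all nonzero }f\in V_j .
\]
\end{lemma}

\begin{proof}
Since $(n/(n+1))^n>1/e$, we can choose $0<\delta<1$ with $(n\delta/(n+\delta))^n\geq1/e$. Let $x$ be a closed point in the closure of the center of $v$, and put
\[
\fa=\{f\in\oo_{X,x}\mid v(f)\geq j\alpha\},\qquad \fb=\fa+\fm_x^{\lceil\delta j\rceil}.
\]
The valuation $v$ shows that $\lct_x(\fa)\leq1/j$. By Theorem \ref{smooth}(2) we get $\lct_x(\fb)\leq 1/j+n/(\delta j)$. By Theorem \ref{smooth}(3),
\[
\dim\oo_{X,x}/\fb\geq\frac{j^n}{n!}\Big(\frac{n\delta}{n+\delta}\Big)^n\geq\frac{j^n}{e\,n!}.
\]
For $j\gg0$ the map $H^0(X,jL)\to\oo_{X,x}/\fb$ is surjective by Theorem \ref{smooth}(1). Let $V_j$ be a complement to its kernel. A nonzero element of $V_j$ does not lie in $\fa$, which is the required inequality.
\end{proof}

Now let $X\dashrightarrow Y$ be a $(K_X+tH)$-non-positive birational contraction such that $K_Y$ and $H_Y$ are $\qq$-Cartier. For a divisorial valuation $v$ put
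\[
\alpha=A_X(v)>0,\qquad \beta=v(L_Y)-v(L).
\]
As $L$ is nef, $\beta\geq0$. By \eqref{rescale}, non-positivity says that $v(K_X)-v(K_Y)\geq u\beta$, that is,
\begin{equation}\label{disc}
A_Y(v)\geq\alpha+u\beta .
\end{equation}
In particular $Y$ is klt. Since the map is a birational contraction, the space $V_j$ of Lemma \ref{sections} is contained in $H^0(Y,jL_Y)$. We have
\begin{equation}\label{window}
j\beta\leq v(\dv f+jL_Y)<j\beta+j\alpha\qquad\text{for all nonzero }f\in V_j .
\end{equation}
Thus a large $\beta$ moves the values of our sections up, but it also increases the log discrepancy. The next two propositions balance these effects.

\begin{proposition}\label{index}
In this situation $\hvol(y,Y)\geq u^{n-1}/e$ for every closed point $y\in Y$. The Cartier index at $y$ of any $\qq$-Cartier Weil divisor is at most $(n+1)^{3n}\,t^{-(n-1)}$.
\end{proposition}

\begin{proof}
Let $v$ be a divisorial valuation centered at $y$. Take $j\gg0$ such that $jL_Y$ is Cartier, and trivialize it at $y$. By \eqref{window}, the space $V_j$ injects into $\fa_{j\beta}(v)/\fa_{j(\alpha+\beta)}(v)$. Letting $j\to\infty$ we obtain
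\[
\vol(v)\big((\alpha+\beta)^n-\beta^n\big)\geq 1/e .
\]
Since $u\leq1$, the inequality \eqref{disc} gives
\[
A_Y(v)^n\geq\sum_{i=0}^{n-1}\binom ni\alpha^{n-i}(u\beta)^i\geq u^{n-1}\big((\alpha+\beta)^n-\beta^n\big).
\]
Hence $A_Y(v)^n\vol(v)\geq u^{n-1}/e$, and the first claim follows from Theorem \ref{xz}(2). By Theorem \ref{xz}(1) and \eqref{rescale}, the index is at most
\[
e\,n^n(n+1)^{2n-2}\,t^{-(n-1)}\leq(n+1)^{3n}\,t^{-(n-1)}.\qedhere
\]
\end{proof}

Proposition \ref{index} and the bound on the length of extremal rays already imply that $C_n$ is finite away from $0$. However, a curve may pass through points of many different indices, so this argument does not bound the numerator by a power of $1/t$. For that we encode the whole contraction in a single singularity. We use the $\zz$-graded cone that describes a flip as a variation of GIT quotients, as in \cite{Tha96}.

\begin{proposition}\label{numerator}
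In the same situation, suppose that $t=b/a$ with $a$ and $b$ coprime positive integers. Let $g\colon Y\to Z$ be a contraction which is not an isomorphism, with $\dim Z>0$. Assume that $H_Y$ is $g$-ample and that $K_Y+tH_Y\sim_{\qq,Z}0$. Then
\[
b\leq3(n+1)^{3n}\,t^{-(n-1)}.
\]
\end{proposition}

\begin{proof}
Let $C$ be a curve contracted by $g$ and let $z=g(C)$. Choose an affine neighborhood $U$ of $z$ such that $K_Y+tH_Y\sim_\qq0$ on $Y_U=g^{-1}(U)$. On $Y_U$ the divisor $L_Y\sim_\qq(m-t)H_Y$ is ample, and $K_Y+uL_Y\sim_\qq0$.

\smallskip
\emph{Step 1. The cone.} Let $\xi$ be a variable and put
\[
R_j=H^0(Y_U,jL_Y),\qquad R=\bigoplus_{j\in\zz}R_j\xi^j,\qquad W=\Spec R .
\]
The subring of non-negative degrees is finitely generated because $L_Y$ is ample. If $g$ is not birational, then $R_j=0$ for $j<0$. If $g$ is birational, then $-uL_Y\sim_\qq K_Y$ is $g$-big, and the subring of non-positive degrees is finitely generated by \cite[Theorem 1.2]{BCHM10}. Hence $W$ is a normal affine variety of dimension $n+1$ with an action of $\Gm$.

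Consider
\[
\pi\colon W^\circ=\Spec_{Y_U}\bigoplus_{j\in\zz}\oo(jL_Y)\xi^j\longrightarrow Y_U .
\]
Since $L_Y$ is ample, $W^\circ$ is an open subset of $W$. Its ring of functions is $R$, so its complement has codimension at least two. The fibers of $\pi$ are one-dimensional, and $\pi$ is a $\Gm$-torsor over the smooth locus. So a Weil divisor $D$ on $Y_U$ defines a Weil divisor $\pi^*D$ on $W$, and
\[
\pi^*L_Y=\dv\xi,\qquad \pi^*K_Y=\dv(\omega\wedge d\xi/\xi)=K_W .
\]
In particular $\pi^*D$ is $\qq$-Cartier whenever $D$ is $\qq$-linearly equivalent to a multiple of $L_Y$. This applies to $K_W$.

If $j\neq0$, then $R_jR_{-j}\subset\fm_z$. Otherwise some effective divisor $\dv f+jL_Y$ would be disjoint from $g^{-1}(z)$, contradicting $L_Y\cdot C>0$. Therefore $\fm_z\oplus\bigoplus_{j\neq0}R_j\xi^j$ is the ideal of a fixed point $o\in W$. It contains every proper homogeneous ideal that contains $\fm_z$. So $o$ lies in the closure of $\pi^{-1}(y)$ for every $y\in g^{-1}(z)$.

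\smallskip
\emph{Step 2. A divisor of large index.} Put $\kappa=ma-b$, so that $u=b/\kappa$. Choose integers $p,q$ with $qa-pb=1$, and let $B=pK_Y+qH_Y$. On $Y_U$ we have $B\sim_\qq\frac1aH_Y$ and $L_Y\sim_\qq\kappa B$. We claim that $\kappa$ divides the Cartier index $r$ of $\pi^*B$ at $o$.

The module of sections of $r\pi^*B$ is $\bigoplus_jH^0(Y_U,rB+jL_Y)\xi^j$. It is free of rank one at $o$, so it is generated at $o$ by a homogeneous element $f\xi^j$. Then $D=\dv f+rB+jL_Y$ is an effective $\qq$-Cartier divisor such that the support of $\pi^*D$ does not contain $o$. By the end of Step 1, $D$ is disjoint from $g^{-1}(z)$. Hence $0=D\cdot C=(r+j\kappa)\,B\cdot C$. As $B\cdot C>0$, the claim follows.

\smallskip
\emph{Step 3. Log discrepancies.} Let $\tilde v$ be an invariant divisorial valuation with a center on $W$. Its restriction $v$ to $\cc(Y)$ is trivial or divisorial, and
\[
\tilde v\Big(\sum f_j\xi^j\Big)=\min_j\big(v(f_j)+j\tilde v(\xi)\big);
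\]
see \cite[Section 4]{BHJ17}. Since $v\geq0$ on $\oo(U)$ and $g$ is proper, $v$ has a center on $Y_U$. Put $c=\tilde v(\xi)-v(L_Y)$, so that
\begin{equation}\label{gauss}
\tilde v(f\xi^j)=v(\dv f+jL_Y)+jc .
\end{equation}
Some positive multiple of $L_Y$ is base point free on $Y_U$, so $c\geq0$.

The valuation $\tilde v$ is monomial on $Y'\times\pp^1$, where $Y'$ is a smooth model on which $v$, if nontrivial, is given by a prime divisor. Hence the log order of $\omega\wedge d\xi/\xi$ at $\tilde v$ equals the log order of $\omega$ at $v$:
\[
A_W(\tilde v)+\tilde v(K_W)=A_Y(v)+v(K_Y).
\]
Write $K_Y+uL_Y=\frac1l\dv\varphi$ on $Y_U$. Then $K_W=\frac1l\dv\varphi-u\dv\xi$, and so $\tilde v(K_W)=v(K_Y)-uc$. Therefore
\begin{equation}\label{discW}
A_W(\tilde v)=A_Y(v)+uc .
\end{equation}
This is positive, because $Y$ is klt and because $c>0$ when $v$ is trivial. Applying this to the exceptional divisors of an equivariant log resolution shows that $W$ is klt.

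\smallskip
\emph{Step 4. The local volume.} Suppose now that $\tilde v$ is centered at $o$. As $\dim Z>0$, there is a nonzero $h\in\fm_z$, and $\nu=v(h)$ is positive. In particular $v$ is divisorial. Let $\alpha$, $\beta$ and $V_j$ be attached to $v$ as above, and put $\gamma=\beta+c$. By \eqref{disc} and \eqref{discW},
\[
A_W(\tilde v)\geq\alpha+u\gamma .
\]
Let $d_j=\lceil j\alpha/\nu\rceil$. By \eqref{window} and \eqref{gauss}, for $i\geq0$ the nonzero elements of $h^{id_j}V_j\xi^j\subset R$ have values in the interval
\[
\big[\,j\gamma+id_j\nu,\ j\gamma+(i+1)d_j\nu\,\big).
\]
For fixed $j$ these intervals are disjoint, and they have length at most $j\alpha+\nu$. The ideal $\fa_\lambda(\tilde v)\cap R$ is homogeneous. So there is a $j_0$, independent of $\lambda$, such that
\begin{align*}
\dim\oo_{W,o}/\fa_\lambda(\tilde v)
&\geq\sum_{j_0\leq j\leq\lambda/(\alpha+\gamma)}\Big\lfloor\frac{\lambda-j\gamma}{j\alpha+\nu}\Big\rfloor\frac{j^n}{e\,n!}\\
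&\geq\frac{1}{e\,n!\,\alpha}\int_0^{\lambda/(\alpha+\gamma)}\big(\lambda-(\alpha+\gamma)x\big)x^{n-1}\,dx-O(\lambda^n)\\
&=\frac{1}{e\,n\,\alpha(\alpha+\gamma)^n}\cdot\frac{\lambda^{n+1}}{(n+1)!}-O(\lambda^n).
\end{align*}
Since $u\leq1$, it follows that
\[
A_W(\tilde v)^{n+1}\vol(\tilde v)\geq\frac{(\alpha+u\gamma)^{n+1}}{e\,n\,\alpha(\alpha+\gamma)^n}\geq\frac{u^n}{e\,n}.
\]
By Theorem \ref{xz}(2) we get $\hvol(o,W)\geq u^n/(en)$.

Step 2 and Theorem \ref{xz}(1) now give $\kappa\leq en(n+1)^{n+1}u^{-n}$. By \eqref{rescale},
\[
b=u\kappa\leq en(n+1)^{n+1}u^{-(n-1)}\leq3(n+1)^{3n}\,t^{-(n-1)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $t=b/a$ be a critical value in lowest terms, and let $g\colon Y\to Z$ be as in Theorem \ref{mmp}. If $\dim Z>0$, which holds whenever $t\neq\tau(X,H)$, then Proposition \ref{numerator} gives $b\leq3(n+1)^{3n}t^{-(n-1)}$. Since $t\leq n+1$, this is at most $3(n+2)^{3n+3}t^{-n}$.

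If $Z$ is a point, polarize $X\times\pp^1$ by $H\boxtimes\oo(1)$. The map $X\times\pp^1\dashrightarrow Y\times\pp^1$ and the projection $Y\times\pp^1\to\pp^1$ satisfy the hypotheses of Proposition \ref{numerator} in dimension $n+1$, with the same $t$. Hence $b\leq3(n+2)^{3n+3}t^{-n}$.

Finally, if $t\geq\epsilon$, then both $b$ and $a\leq b/\epsilon$ are bounded in terms of $n$ and $\epsilon$.
\end{proof}

For several divisors we combine Proposition \ref{index} with the bound on the length of extremal rays. The use of curves of minimal degree in this context goes back to Shokurov \cite{Sho96}.

\begin{proof}[Proof of Theorem \ref{geography}]
We may assume $\epsilon\leq1$. Let $N=\lfloor(n+1)^{3n}\epsilon^{-(n-1)}\rfloor$. Let $\mathcal{A}$ consist of all hyperplanes $a_0+\sum a_it_i=0$ whose coefficients lie in $\frac1{N!}\zz$ and have absolute value at most $2n/\epsilon$. The component $\Omega$ is open and convex. For $\mathbf{t}\in\Omega$ write $D_{\mathbf t}=K_X+\sum t_iH_i$, and use the same symbols for pushforwards. Given $\mathbf t$, we can replace the $H_i$ by general $\qq$-linearly equivalent divisors so that $(X,\sum t_iH_i)$ is klt.

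\smallskip
\emph{Claim.} Let $X\dashrightarrow Y$ be a birational contraction to a $\qq$-factorial variety which is $D_{\mathbf t}$-non-positive for all $\mathbf t\in\Omega$. If an extremal ray $R$ of $Y$ is $D_{\mathbf t}$-negative for one $\mathbf t\in\Omega$, then it is so for all $\mathbf t\in\Omega$.

\smallskip
Suppose not. Then the affine function $\mathbf t\mapsto D_{\mathbf t}\cdot R$ is nonconstant and vanishes at some $\mathbf t'\in\Omega$. If $K_Y\cdot R>0$, then $H_i\cdot R<0$ for some $i$. As $H_i$ is movable on $Y$, the contraction of $R$ is small. In this case we replace $Y$ by the flip and $R$ by the flipped ray. All intersection numbers with $R$ are multiplied by the same negative number, and the map from $X$ is still $D_{\mathbf t'}$-non-positive. So we may assume that $K_Y\cdot R\leq0$.

Since $D_{\mathbf t'}-(K_X+\epsilon H_1)$ is nef on $X$, the map $X\dashrightarrow Y$ is $(K_X+\epsilon H_1)$-non-positive. By Proposition \ref{index}, $N!$ times any Weil divisor on $Y$ is Cartier. Let $\Gamma$ be a curve in $R$ of minimal degree with respect to an ample divisor. The numbers $a_0=K_Y\cdot\Gamma\leq0$ and $a_i=H_i\cdot\Gamma$ lie in $\frac1{N!}\zz$, and $a_0+\sum a_it_i'=0$.

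For every subset $J$ of $\{1,\dots,k\}$, the pair $(Y,\sum_{i\in J}t_i'H_i)$ is klt. By the bound on the length of extremal rays \cite[Theorem 3.8.1]{BCHM10} and the minimality of $\Gamma$,
\[
a_0+\sum_{i\in J}t_i'a_i\geq-2n .
\]
Taking $J=\emptyset$ gives $|a_0|\leq2n$. Taking $J=\{i\mid a_i<0\}$ gives $\sum_{a_i>0}t_i'a_i\leq2n$. It follows that
\[
\sum_{a_i<0}t_i'|a_i|=a_0+\sum_{a_i>0}t_i'a_i\leq2n .
\]
So $|a_i|\leq2n/\epsilon$ for all $i$. Thus $\mathbf t'$ lies on a hyperplane of $\mathcal{A}$, a contradiction. This proves the claim.

Fix $\mathbf t\in\Omega$ and run a $D_{\mathbf t}$-MMP with scaling, which terminates by \cite{BCHM10}. By the claim and induction, each step is $D_{\mathbf t'}$-negative for all $\mathbf t'\in\Omega$. If we end with a Mori fiber space, then no $D_{\mathbf t'}$ is pseudo-effective. Otherwise we end with a minimal model $Y$. By the claim and the Cone Theorem, every $D_{\mathbf t'}$ is nef on $Y$, and hence semiample by the base point free theorem. For a curve $C\subset Y$, the affine function $\mathbf t'\mapsto D_{\mathbf t'}\cdot C$ is non-negative on the open set $\Omega$. So it vanishes everywhere or nowhere on $\Omega$. Therefore all the $D_{\mathbf t'}$ define the same contraction of $Y$.
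\end{proof}

\section{Growth of critical values}

In this section we prove Theorem \ref{growth} and show that the hypotheses of Theorem \ref{main} cannot be relaxed in the ways that are possible for $\tau$. The examples are toric, and we use the adjoint polytopes of \cite{DHNP13}.

Let $P$ be a smooth lattice polytope, and let $(X,H)$ be the associated polarized toric manifold. Write the facet inequalities as $\ell_\rho\geq0$, where the linear part of $\ell_\rho$ is primitive, and let $D_\rho$ be the corresponding divisors. Let $\Delta$ be a reduced invariant divisor, possibly zero. The critical values of $(X,\Delta,H)$ are defined by the $(K_X+\Delta)$-MMP with scaling of $H$. For $s>0$ put
\[
P(s)=\{\ell_\rho\geq s\text{ for }D_\rho\not\subset\Delta,\quad \ell_\rho\geq0\text{ for }D_\rho\subset\Delta\}.
\]
This is the polytope of $H+s(K_X+\Delta)$.

\begin{lemma}\label{kink}
Let $w$ be a linear function. Let $f_1\neq f_2$ be affine functions of $s$ such that $w\geq\max\{f_1(s),f_2(s)\}$ on $P(s)$ for all $s>0$. Suppose that $w=f_1(s_0)=f_2(s_0)$ at some point of $P(s_0)$. Then $1/s_0$ is a critical value.
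\end{lemma}

\begin{proof}
Suppose not. Since $P(s_0)$ is nonempty, there is a model $X_i$ on which the pushforward of $H+s(K_X+\Delta)$ is nef and has polytope $P(s)$, for all $s$ near $s_0$. Choose a maximal cone of the fan of $X_i$ containing $w$. The minimum of $w$ on $P(s)$ is attained at the point where the inequalities given by the rays of this cone are equalities. So the minimum is an affine function of $s$ near $s_0$. It dominates $f_1$ and $f_2$ and agrees with both at $s_0$. Hence it equals both, a contradiction.
\end{proof}

The building block is the following polytope. For an integer $b\geq2$, an integer $d>b$ and an integer $d'>bd$, let $Q_b\subset\rr^3$ be defined by
\begin{gather*}
x\geq0,\qquad x'\geq0,\qquad x+x'\leq d',\qquad -d\leq y\leq d,\\
F_j:=x+x'+jy+\tbinom j2\geq0\qquad(1\leq j\leq b).
\end{gather*}
The facets $F_j=0$ and $F_{j+1}=0$ meet at height $y=-j$. The vertices are of the following kinds, up to exchanging $x$ and $x'$:
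\begin{itemize}
\item $x=x'=0$, together with $F_1=0$ or $y=d$;
\item $x=F_j=F_{j+1}=0$ for $1\leq j<b$;
\item $x=F_b=0$ and $y=-d$;
\item $x=0$, $x+x'=d'$ and $y=\pm d$.
\end{itemize}
In each case the three normals form a lattice basis, so $Q_b$ is a smooth lattice polytope. Its vertices have $y\in\{0,-1,\dots,-(b-1),\pm d\}$. Its primitive edge directions either have $y=0$, or are $(0,0,1)$, $(j,0,-1)$ or $(0,j,-1)$ up to sign. So $y$ takes only the values $0$ and $\pm1$ on them.

\begin{proof}[Proof of Theorem \ref{growth}]
Let $\ell$ be a large integer and choose distinct odd primes $b_1,\dots,b_k$ in $[\ell,2\ell]$. Put
\[
\sigma=\sum_i\frac1{b_i}\leq1,\qquad \Pi=\prod_ib_i,\qquad q=\Pi(1+\sigma).
\]
The integer $q$ is prime to $\Pi$, and $\ell^k\leq q\leq2(2\ell)^k$. It has at most $k$ prime factors that are at least $4\ell^2$. So we can choose a prime $N\in[4\ell^2,8\ell^2]$ that does not divide $q$. Let $M=N+\sum_i(b_i-1)/2$.

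Suppose first that $n=3k$. Take $d$ and then $d'$ sufficiently large, and let
\[
P=\big(Q_{b_1}\times\dots\times Q_{b_k}\big)\cap\{y_1+\dots+y_k\geq-M\}.
\]
Since $\sum b_i<M<d$, the hyperplane $\sum y_i=-M$ contains no vertex of the product. On the primitive direction of any edge that it crosses, $\sum y_i$ takes the value $\pm1$. Hence the new vertices are lattice points and are smooth, so $P$ is a smooth lattice polytope. The inequalities $x_i\geq0$, $x_i'\geq0$, $F_{b_i}\geq0$ and $\sum y_i\geq-M$ all define facets of $P$.

We apply Lemma \ref{kink} with $\Delta=0$ and
\[
w=\sum_i\frac{x_i+x_i'+b_iy_i}{b_i}.
\]
On $P(s)$, the inequalities $F_{b_i}\geq s$ give $w\geq\sigma s+N-M$. The inequalities $x_i,x_i'\geq s$ and $\sum y_i\geq s-M$ give $w\geq(2\sigma+1)s-M$. The two bounds agree at
\[
s_0=\frac{N}{1+\sigma}\geq2\ell^2 .
\]
Consider the point with
\[
x_i=x_i'=s_0,\qquad y_i=-\frac{s_0}{b_i}-\frac{b_i-1}{2}.
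\]
There $F_{b_i}=s_0$ and $\sum y_i=s_0-M$, so $w$ attains both bounds. In the $i$-th factor we have, for $j\leq b_i$,
\[
F_j-s_0=(b_i-j)\Big(\frac{s_0}{b_i}-\frac j2\Big)\geq0,
\]
because $s_0\geq2\ell^2\geq b_i^2/2$. The remaining inequalities of $P(s_0)$ hold because $d$ and $d'$ are large. By Lemma \ref{kink},
\[
t=\frac{1+\sigma}{N}=\frac{q}{\Pi N}
\]
is a critical value. The last fraction is in lowest terms, and $\frac1{8\ell^2}\leq t\leq\frac1{2\ell^2}$. So the numerator of $t$ is $q\geq\ell^k\geq(8t)^{-k/2}$, and $t\to0$ as $\ell\to\infty$.

If $n>3k$, we multiply $P$ by $n-3k$ long segments and place the point at their midpoints.
\end{proof}

The next example shows that Theorem \ref{main} needs both smoothness and ampleness.

\begin{example}\label{nef}
Let $\mu\colon X_b\to\pp^3$ be the blow-up of a point with weights $(1,1,b)$, and let $E$ be the exceptional divisor. For $b\geq2$ the only singularity of $X_b$ is the terminal point $\frac1b(1,1,-1)$. For $d\gg0$ the divisor $H=\mu^*\oo(d)-bE$ is ample and Cartier, and
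\[
K_{X_b}+tH=\mu^*\oo(td-4)+(b+1-tb)E .
\]
The ample model is $X_b$ for $t>1+1/b$, and it is $\pp^3$ for $4/d<t\leq1+1/b$. So the critical values of polarized terminal threefolds accumulate at $1$.

Now pull $H$ back to a resolution of $X_b$. Since $X_b$ is terminal, the ample models do not change. So the same accumulation occurs for nef and big divisors on smooth threefolds.
\end{example}

With a reduced boundary, the pseudo-effective thresholds satisfy the ascending chain condition \cite{DiC16}. The intermediate critical values do not.

\begin{example}\label{log}
For $b\geq1$ consider the smooth lattice polytope
\[
0\leq y\leq4,\qquad 0\leq x\leq y+3,\qquad 0\leq z\leq by+1 .
\]
It defines a $\pp^1\times\pp^1$-bundle over $\pp^1$. Let $\Delta$ be the sum of the divisors given by the facets $y=0$ and $z=0$. On $P(s)$ we have $y\geq2s-3$ and $y\geq(s-1)/b$. For $s_0=(3b-1)/(2b-1)$, the point $\big(s_0,\frac1{2b-1},0\big)$ lies in $P(s_0)$ and attains both bounds. By Lemma \ref{kink}, the numbers $(2b-1)/(3b-1)$ are critical values. They strictly increase to $2/3$.
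\end{example}

\end{document}
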